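\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\mathbb G}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\spe}{sp}

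\begin{document}

\title[The purity conjecture for multiplicative quiver varieties]{The Kirwan map and the purity conjecture for multiplicative quiver varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the image and the kernel of the Kirwan map for the multiplicative quiver variety of an arbitrary finite quiver at a generic parameter. The image is the pure part of the cohomology, and its Betti numbers are the coefficients of the Kac polynomial. For an indivisible dimension vector it is isomorphic as a ring to the cohomology of the Nakajima quiver variety. In particular these varieties are connected, and they are non-empty exactly when the dimension vector is a root. As an application we obtain the purity conjecture of Hausel, Letellier and Rodriguez-Villegas for generic character varieties of any genus.
\end{abstract}

\maketitle

\section{Introduction}

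The Morse theory of the norm-square of a moment map reduces questions about the topology of a quotient to questions about the ambient space. When the ambient space is smooth, it shows that equivariant classes generate the cohomology of the quotient \cite{Kir84}. The case of quiver representations is treated in \cite{HW11}. Wilkin \cite{Wil17} showed that the stratification, and the structure of the gradient flow near the critical sets, survive on the singular space of representations satisfying a set of relations. The topological consequences do not follow automatically, and they depend on the relations. For the preprojective relation, which defines Nakajima's quiver varieties, the Kirwan map is surjective \cite{MN18} and the Betti numbers are the coefficients of the Kac polynomial \cite{CBV04}.

Much less is known for the multiplicative preprojective relation of Crawley-Boevey and Shaw \cite{CBS06}, whose moduli spaces include the character varieties of punctured surfaces as open subsets. This relation is not homogeneous, so there is no contracting action of $\C^*$, and the mixed Hodge structure on cohomology is in general not pure. The \emph{purity conjecture} predicts that its pure part recovers the additive theory. It was formulated for character varieties in \cite{Hau05}, \cite{HRV08} and \cite{HLRV11}, and the same question for multiplicative quiver varieties is raised in \cite{MN21}. The goal of this paper is to prove it for every finite quiver at every generic parameter.

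Full definitions are given in Section \ref{sec:background}. Let $Q$ be a finite quiver with vertices $\mathcal I$ and edges $\mathcal E$, where loops are allowed. Let $\bar{\mathcal E}=\mathcal E\cup\mathcal E^*$ be the edges of its double, listed in a fixed order, and put $\sigma=1$ on $\mathcal E$ and $\sigma=-1$ on $\mathcal E^*$. For a dimension vector ${\bf v}\neq0$ and $q\in(\C^*)^{\mathcal I}$, the multiplicative relation is
\begin{equation}\label{eqn:mult}
\prod_{h(a)=i}(1+x_ax_{a^*})^{\sigma(a)}=q_i\qquad(i\in\mathcal I),
\end{equation}
with every factor invertible. Write $q^{\bf u}=\prod_iq_i^{u_i}$, and call $q$ \emph{generic} if $q^{\bf v}=1$ and $q^{\bf u}\ne1$ for $0<{\bf u}<{\bf v}$. Generic parameters exist for every ${\bf v}$. For such $q$ the group $PG_{\bf v}=\prod_i\GL(v_i)/\C^*$ acts freely on the solutions. The quotient $\cM_q(Q,{\bf v})$ is a smooth affine variety of dimension $2p({\bf v})$, where
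\[
p({\bf v})=1-\sum_iv_i^2+\sum_{a\in\mathcal E}v_{t(a)}v_{h(a)} .
\]
If ${\bf v}$ is indivisible, the additive relation $\sum_{h(a)=i}\sigma(a)x_ax_{a^*}=\zeta_i$ with generic $\zeta$ defines the Nakajima quiver variety $\mathfrak M_\zeta(Q,{\bf v})$.

Cohomology has rational coefficients throughout. The \emph{pure cohomology} of a smooth variety is the subring $PH^*=\bigoplus_jW_jH^j$. Let $A_{\bf v}$ be the Kac polynomial, which counts the absolutely indecomposable representations of $Q$ of dimension ${\bf v}$ over finite fields. The main result is the following.

\begin{theorem}\label{thm:main}
Let $Q$ be a finite quiver and let $q$ be generic for ${\bf v}$.
\begin{enumerate}
\item The Kirwan map $H^*(BPG_{\bf v})\to PH^*(\cM_q(Q,{\bf v}))$ is surjective, and its kernel does not depend on $q$.
\item $\sum_j\dim PH^{2j}(\cM_q(Q,{\bf v}))\,x^j=x^{p({\bf v})}A_{\bf v}(x^{-1})$.
\item If ${\bf v}$ is indivisible, then the kernel equals that of the Kirwan map of $\mathfrak M_\zeta(Q,{\bf v})$. Hence there is an isomorphism of graded rings
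\[
PH^*(\cM_q(Q,{\bf v}))\cong H^*(\mathfrak M_\zeta(Q,{\bf v}))
\]
which matches the tautological classes.
\end{enumerate}
\end{theorem}

By Kac's theorem \cite{Kac83}, $A_{\bf v}\neq0$ exactly when ${\bf v}$ is a positive root. The degree zero part of the theorem therefore gives the following.

\begin{corollary}
For generic $q$, the variety $\cM_q(Q,{\bf v})$ is non-empty if and only if ${\bf v}$ is a positive root, and it is then connected.
\end{corollary}

Now let $C_1,\dots,C_k\subset\GL(n)$, $k\geq1$, be semisimple conjugacy classes which are generic in the sense of \cite{HLRV11}, and let $\boldsymbol\mu$ record the multiplicities of their eigenvalues. Let $\cM_B$ be the corresponding character variety of a surface of genus $g$ with $k$ punctures. The associated comet-shaped quiver has $g$ loops at a central vertex of dimension $n$ and one leg for each puncture. Denote its dimension vector by ${\bf v}_{\boldsymbol\mu}$.

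\begin{theorem}\label{thm:character}
The ring $PH^*(\cM_B)$ is generated by the characteristic classes of the eigenbundles of the local monodromies, and
\[
\sum_j\dim PH^{2j}(\cM_B)\,x^j=x^{p({\bf v}_{\boldsymbol\mu})}A_{{\bf v}_{\boldsymbol\mu}}(x^{-1}).
\]
If $\boldsymbol\mu$ is indivisible, this ring is isomorphic to the cohomology ring of the comet-shaped Nakajima quiver variety.
\end{theorem}

The closest earlier result is that of McGerty and Nevins \cite{MN21}. They proved that tautological classes generate the pure cohomology of each connected component of a smooth multiplicative quiver variety. Their argument does not determine the relations or the number of components. Generic character varieties were shown to be connected in \cite{HLRV13a}, and Mellit \cite{Mel19}, \cite{Mel20} computed their Betti numbers and proved the curious hard Lefschetz theorem for them. The curious symmetry exchanges the pure part with the middle cohomology, as is visible in \cite{HRV08}. For indivisible $\boldsymbol\mu$, Theorem \ref{thm:character} can therefore be deduced quickly from Mellit's theorems and \cite{MN18}. We give this deduction for the sphere in Proposition \ref{prop:generic}; it may be known to experts. Mellit's computation uses Higgs bundles, which are not available for a general quiver. The main work here is the passage from punctured spheres to arbitrary quivers.

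To do this we cut the quiver at the midpoint of each edge. Each vertex becomes a punctured sphere, and the edges are recorded by a complex of sheaves on the space of local monodromies. The simple constituents of this complex come from Springer theory. The resulting eigenvalues at a vertex are not generic, and we control them with the Harder--Narasimhan stratification. In the multiplicative case its long exact sequences are right exact on pure parts. In the additive case they are short exact. This is enough to show that specialisation from one relation to the other is an isomorphism on pure parts.

We make no claim about the cohomology of higher weight, or about the resolutions that occur at non-generic $q$ for a general quiver.

\subsection{Organisation of the paper}
Section \ref{sec:background} defines a family of relations joining the additive and multiplicative ones, and collects the results on weights and the earlier theorems that we use. Section \ref{sec:vertex} studies a single vertex with arbitrary eigenvalues. In Section \ref{sec:gluing} we glue the vertices together and prove the main theorems.

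\section{Background results for quivers with relations}\label{sec:background}

This section sets up the notation. Section \ref{subsec:flags} introduces quiver varieties with marked flags, Sections \ref{subsec:weights} and \ref{subsec:sp} contain the cohomological tools, and Section \ref{subsec:known} states the theorems quoted from the literature.

\subsection{Quiver varieties with marked flags}\label{subsec:flags}

We may assume that every $v_i$ is positive. Put $V_i=\C^{v_i}$ and $G=\prod_i\GL(V_i)$. For $\eps\in\C$, the square matrices $y$ with $1+\eps y$ invertible form a group under
\[
y*y'=y+y'+\eps yy'.
\]
Write $y^{[1]}=y$ and let $y^{[-1]}$ be the inverse. For $\eps=0$ this is the additive group, and for $\eps\ne0$ the map $y\mapsto1+\eps y$ identifies it with the general linear group. The group of $1\times1$ matrices is denoted $\G_\eps$.

Fix a finite ordered set $\mathcal P$ of \emph{marked points} and a surjection $i:\mathcal P\to\mathcal I$. A \emph{label} is a pair $(p,m)$ with $1\le m\le v_{i(p)}$. A set $D$ of labels is \emph{balanced} if it has the same number of elements over any two marked points at the same vertex. Given an element $\xi_{p,m}\in\G_\eps$ for each label, let $\xi(D)$ be the product of these elements over $D$. We only consider $\xi$ for which the product over all labels is $0$. Such a $\xi$ is \emph{generic} if $\xi(D)\ne0$ for every other non-empty balanced $D$. For fixed $\eps$ the generic $\xi$ form a connected smooth variety.

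To include character varieties, we also fix a possibly empty set $\mathcal L\subset\mathcal E$ of loops. Let $R\subset\Rep(\bar Q,{\bf v})$ be the open subset on which $x_a$ is invertible for all $a\in\mathcal L$.

\begin{definition}
A point of $X(\eps,\xi)$ consists of $x\in R$ and, for each $p\in\mathcal P$, a complete flag $F_p$ in $V_{i(p)}$ and an endomorphism $y_p$ which preserves $F_p$ and acts on $F_{p,m}/F_{p,m-1}$ by $\xi_{p,m}$. We require each $1+\eps x_ax_{a^*}$ to be invertible, and
\begin{equation}\label{eqn:relation}
\Big(\mathop{*}_{h(a)=i}(x_ax_{a^*})^{[\sigma(a)]}\Big)*\Big(\mathop{*}_{i(p)=i}y_p\Big)=0\qquad(i\in\mathcal I).
\end{equation}
\end{definition}

For $\eps\ne0$, rescaling gives $X(\eps,\xi)\cong X(1,\eps\xi)$. Let $S$ be the polynomial ring with one generator of degree two for each label. The first Chern classes of the lines $F_{p,m}/F_{p,m-1}$ define the Kirwan map
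\[
\kappa:S\to H^*_G(X(\eps,\xi)).
\]

The pair $(y_p,F_p)$ is equivalent to a representation of a leg with dimensions $v_{i(p)}-1,\dots,1$ which satisfies the relations on the leg and has injective inward maps \cite[Sec.~8]{CBS06}, \cite[Sec.~4]{Yam08}. Thus for $\mathcal L=\emptyset$ we are studying the additive or multiplicative relation on an enlarged quiver.

With $\eps$ and $\xi$ fixed, the cokernel of the derivative of \eqref{eqn:relation} is dual to the space of endomorphisms which commute with $x$ and the $y_p$ and preserve the flags (cf.\ \cite[Thm.~1.10]{CBS06}). The scalars account for the condition on the product of all the $\xi_{p,m}$. So the family $X(\eps,\xi)$ is smooth over the space of pairs $(\eps,\xi)$ at each point with only scalar endomorphisms. An invariant collection of subspaces determines a balanced set $D$, and taking determinants or traces gives $\xi(D)=0$. Hence for generic $\xi$ every point is irreducible, the family is smooth, and $G/\C^*$ acts freely. In that case $H^*_G(X)\cong H^*(X/G)\otimes H^*(B\C^*)$.

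\subsection{Weights and pure cohomology}\label{subsec:weights}

We use Saito's mixed Hodge modules \cite{Sai90}. Equivariant statements reduce to ordinary ones in any given range of degrees, by using a finite-dimensional approximation to the Borel construction. We need the following facts.
\begin{itemize}
\item The functors $f_*$ and $f^!$ preserve complexes of weights $\ge0$, and proper direct images preserve purity.
\item Pure Hodge modules form a semisimple category.
\item There are no non-zero morphisms from a complex of weights $\le0$ to one of weights $\geq1$.
\end{itemize}

If $H^j$ has weights $\ge j$ for each $j$, write $PH=\bigoplus_jW_jH^j$. This applies to Borel--Moore homology $H^{\BM}(X)=H^*(X,\omega_X)$, since the dualising complex $\omega_X$ has weights $\ge0$. For smooth $X$ it agrees with pure cohomology under Poincar\'e duality. A triangle $\mathcal G'\to\mathcal G\to\mathcal G''$ of complexes of weights $\ge0$ gives an exact sequence
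\begin{equation}\label{eqn:right-exact}
PH(\mathcal G')\to PH(\mathcal G)\to PH(\mathcal G'')\to0,
\end{equation}
because $W_jH^{j+1}(\mathcal G')=0$. In particular, restriction to an open subset is surjective on $PH^{\BM}$, and its kernel comes from the complement. For a torus, and hence for any non-empty open subset of a torus, $PH^{\BM}$ is spanned by the fundamental class.

\begin{lemma}\label{lem:fibration}
Let $\pi:X\to Y$ be a smooth morphism of varieties of constant relative dimension. Let $A\subset H^*(X)$ be the subring generated by the Chern classes of some algebraic vector bundles, and suppose that $A\to PH^*(\pi^{-1}(y))$ is surjective for every $y\in Y$.
\begin{enumerate}
\item For each subvariety $Y'\subset Y$, the space $PH^{\BM}(\pi^{-1}Y')$ is spanned by the classes $a\cap\pi^*b$ with $a\in A$ and $b\in PH^{\BM}(Y')$.
\item If $Y$ is a torus, then $PH^*(X)=A$, and restriction to a general fibre is injective on $A$.
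\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth connected open subset $Y^\circ\subset Y'$ over which $\pi$ is topologically locally trivial. Choose monomials in the Chern classes which restrict to a basis of the pure cohomology of one fibre over $Y^\circ$, and hence of all of them. They define a morphism $\bigoplus\Q(-j)[-2j]\to\pi_*\Q$ on $Y^\circ$. The $j$-th cohomology sheaf of its cone is a variation of weights $\ge j+1$. So the monomials generate $PH^*(\pi^{-1}Y^\circ)$ over $PH^*(Y^\circ)$. Part (1) follows from \eqref{eqn:right-exact} by Noetherian induction.

Let $Y'=Y$ be a torus. Then (1) gives $PH^*(X)=A$. Since $PH^*(Y^\circ)=\Q$, a class in $A$ which vanishes on a fibre over $Y^\circ$ vanishes on $\pi^{-1}Y^\circ$. It therefore comes from $\pi^{-1}(Y\setminus Y^\circ)$. By (1) it is a sum of classes $a\cap\pi^*b$, with $b$ in the image of $PH^{\BM}(Y\setminus Y^\circ)\to PH^{\BM}(Y)$. This image is zero for degree reasons.
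\end{proof}

Suppose that the Borel--Moore homology of a smooth family $X(\eps,\xi)$ forms a local system over a connected base. Then the weight filtration and the classes $\kappa(f)$ are flat. So the kernel of $\kappa$ is constant, and if $\kappa$ maps onto the pure cohomology of one fibre then it does so for all of them. We use this remark twice below.

\subsection{Specialisation}\label{subsec:sp}

Let $Z\to C$ be a $G$-invariant morphism to a Zariski open neighbourhood $C$ of $0\in\C$, and let $\mathcal G$ be an equivariant constructible complex on $Z$. Write $\iota_\eps:Z_\eps\to Z$ for the inclusion of a fibre. By base change, the groups $H^*_G(Z_\eps,\iota_\eps^!\mathcal G)$ are dual to the stalks of constructible sheaves on $C$, which are locally constant on a small punctured disc. Dualising the map from the stalk at $0$ to the stalk at a small real $\eps>0$ gives
\[
\spe:H^*_G(Z_\eps,\iota_\eps^!\mathcal G)\to H^*_G(Z_0,\iota_0^!\mathcal G).
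\]
This map is natural in $\mathcal G$. Hence it commutes with long exact sequences and with cap product by classes in $H^*_G(Z)$. If $Z\to C$ is smooth and $\mathcal G=\omega_Z$, then $\spe[Z_\eps]=[Z_0]$. We only use $\spe$ as a linear map, and we only apply it to finitely many complexes at a time.

The parameters will vary along the following curve. Choose integers $\zeta_{p,m}$ which are generic for $\eps=0$, and put
\begin{equation}\label{eqn:curve}
\xi(\eps)_{p,m}=\big((1+\eps)^{\zeta_{p,m}}-1\big)/\eps,\qquad\xi(0)=\zeta .
\end{equation}
Then $\xi(\eps)$ is generic for all $\eps$ in a Zariski open neighbourhood $C$ of $0$.

\subsection{Earlier results on the Kirwan map}\label{subsec:known}

\begin{theorem}\label{thm:additive}
Consider the Nakajima quiver varieties of a fixed quiver, with a fixed dimension vector having an entry equal to one.
\begin{enumerate}
\item \cite{MN18} If the pair consisting of the stability parameter and the complex parameter is generic, then the Chern classes of the tautological bundles generate the cohomology.
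\item \cite[Cor.~4.2]{Nak94}, \cite{Bal23} The generic pairs form a connected set, over which the varieties and their tautological bundles form a topologically locally trivial family.
\end{enumerate}
\end{theorem}

Apply this to the quiver with legs attached. It shows that for $\mathcal L=\emptyset$ and generic $\xi$, the map $\kappa:S\to H^*_G(X(0,\xi))$ is surjective and its kernel is independent of $\xi$. We denote this ideal by $K$.

\begin{lemma}\label{lem:loops}
For any $\mathcal L$ and generic $\xi$, the map $\kappa$ induces an isomorphism $S/K\cong PH^*_G(X(0,\xi))$.
\end{lemma}

\begin{proof}
The variety is open in the one for $\mathcal L=\emptyset$, and restriction is surjective on pure cohomology. The translations $x_a\mapsto x_a+c$ for $a\in\mathcal L$ preserve the additive relation, are homotopic to the identity, and move any compact subset of the quotient into this open subset. So restriction is also injective.
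\end{proof}

\begin{theorem}[{\cite[Thm.~1.2]{MN21}}]\label{thm:MN}
If the stable locus of a multiplicative quiver variety is connected, then its pure cohomology is generated by the Chern classes of the tautological bundles.
\end{theorem}

\begin{theorem}\label{thm:Mellit}
Let $M$ be the $\GL(n)$ character variety of the sphere with $k\ge3$ punctures and generic regular semisimple monodromies. Let $M_0$ be its additive analogue, and let $d$ be their dimension.
\begin{enumerate}
\item \cite{Mel19} Only even weights occur in $H^*(M)$, and
\[
\mathrm{Gr}^W_{d-2l}H^j(M)\cong\mathrm{Gr}^W_{d+2l}H^{j+2l}(M)\quad\text{for all $j$ and all $l\ge0$.}
\]
\item \cite{HLRV11}, \cite{Mel18}, \cite{Mel20} There is a symmetric polynomial $\mathbb H(z,w)$ in $z^2$ and $w^2$ such that
\[
\sum_j\dim H^j_c(M)\,x^j=x^d\,\mathbb H(-1,x),\qquad\sum_j\dim H^j_c(M_0)\,x^j=x^d\,\mathbb H(0,x).
\]
\end{enumerate}
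\end{theorem}

\section{Structure of the space of representations at a vertex}\label{sec:vertex}

In this section the quiver has one vertex of dimension $n$, no edges and $k$ marked points, and the eigenvalues are allowed to vary. The main result is Proposition \ref{prop:stable}, which bounds the pure cohomology of families of stable objects.

Let $D=\{1,\dots,k\}\times\{1,\dots,n\}$. A \emph{flagged system} with labels $D$ is a tuple $(y_j,F_j)_{j=1}^k$ such that $y_j$ preserves the complete flag $F_j$ in $\C^n$ and $y_1*\dots*y_k=0$. These form a variety $\cY_\eps(D)$, with an eigenvalue map to
\[
T_\eps(D)=\{s\in\G_\eps^D:s(D)=0\}.
\]
The ring $S$ and the ideal $K$ for this quiver are denoted $S_D$ and $K_D$. We use the same notation for any balanced subset of $D$, keeping the inherited labels.

\subsection{A decomposition into cells}

We will repeatedly meet the following system of equations. Take a finite directed graph with an element $b_r$ of a commutative group at each node $r$, and an unknown $z_l$ on each edge. The \emph{flow equation} at $r$ says that the product of the incoming $z_l$ and of the inverses of the outgoing $z_l$ is $b_r$. These equations are solvable if and only if the product of the $b_r$ over each component is trivial. In that case the unknowns outside a spanning forest are free, and they determine the others.

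The next lemma is Mellit's cell decomposition \cite{Mel19}, with all the eigenvalues allowed to vary. Take $\eps=1$, and write $g_j=1+y_j$ and $e_{j,m}=1+s_{j,m}$.

\begin{lemma}\label{lem:cells}
The subvariety of $\cY_1(D)$ on which $F_k$ is the standard flag has a finite filtration by closed subsets whose successive differences have the following form. Each is the product of an affine space with the space of solutions $(e,z)$, with entries in $\C^*$, of the flow equations on a graph with nodes $1,\dots,n$, where
\[
b_r=\eta_r\prod_{j=1}^ke_{j,\pi_j(r)} .
\]
Here the $\pi_j$ are permutations, $\eta_r=\pm1$, and the product of the $\eta_r$ over each component is $1$.
\end{lemma}

\begin{proof}
Let $U$ be the group of upper unitriangular matrices. Let $s_i$ be the permutation matrix of a simple transposition, let $u_i(z)\in U$ be the corresponding elementary matrix, and put $B_i(z)=u_i(z)s_i$. We choose $(g_j,F_j)$ for $j=1,\dots,k-1$ in turn. At each stage we stratify so that the partial product has the form $uNu'$, where $u,u'\in U$ depend algebraically on the data and $N$ is a monomial matrix with a fixed underlying permutation.

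Conjugate the next pair $(g_j,F_j)$ by $u'$, and stratify by the Bruhat cell $w$ of the resulting flag. The conjugated matrix is $(vw)\,e_j\,b\,(vw)^{-1}$. Here $vw$ is a product of factors $B_i(z)$ along a reduced word for $w$, the matrix $e_j$ is diagonal, and $b\in U$. Similarly, $bw^{-1}$ is a product of factors $B_i(z)$ along a reduced word for $w^{-1}$, followed by an element of $U$. All the $z$ are free coordinates. It remains to see how $N$ changes on right multiplication by $e_j$ or $B_i(z)$.

The first changes $N$ to $Ne_j$. For the second, moving $u'$ to the right translates the coordinate $z$, so consider $NB_i(z)$. If $s_i$ increases the length of the permutation, then $N$ becomes $Ns_i$ and $z$ is a free affine coordinate. Otherwise we split into two strata. For $z=0$ we get $Ns_i$. For $z\ne0$, the identity
\[
s_iu_i(z)s_i=u_i(z^{-1})\,s_i\diag(z,-z^{-1})\,u_i(z^{-1})
\]
shows that $N$ becomes $N\diag(z,-z^{-1})$, where the two entries are in positions $i$ and $i+1$. In this last case we add an edge to the graph, joining the two rows of $N$ that have been rescaled.

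At the end we keep the strata on which $N$ is diagonal. On these $g_k$ is determined, and $e_k=N^{-1}$. Each row of $N$ has acquired one eigenvalue from each $e_j$ with $j<k$, so this equation is the stated system.

Each edge contributes one sign $-1$. The word in the $s_i$ that we used has product $1$, and so does the subword obtained by omitting the letters that gave edges. It follows that the ordered product of the transpositions of rows given by the edges is the identity. Therefore each component has an even number of edges.
\end{proof}

\begin{proposition}\label{prop:generic}
For generic $\xi\in T_1(D)$, the map $\kappa$ induces an isomorphism $S_D/K_D\cong PH^*_G(X(1,\xi))$. In particular $X(1,\xi)$ is connected or empty.
\end{proposition}

\begin{proof}
A component of a graph in Lemma \ref{lem:cells} gives a balanced set of labels with trivial product. So over the generic locus, a stratum with disconnected graph is empty, and a stratum with connected graph is a trivial family. The Borel--Moore homology is therefore locally constant, and it suffices to treat one generic $\xi$.

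Take $\xi$ on the curve \eqref{eqn:curve}, with $\zeta$ having distinct entries and $\eps>0$ small. Let $M$ and $M_0$ be the quotients of $X(\eps,\xi(\eps))$ and $X(0,\zeta)$. They are smooth of dimension $d=(k-2)n^2-kn+2$. If $k\le2$, then both are points (for $n=1$) or both are empty. If $k\ge3$, then Theorem \ref{thm:Mellit}(1) identifies $PH^{d-2l}(M)$ with $\mathrm{Gr}^W_{d+2l}H^d(M)$. Since $M$ is smooth and affine, summing over $l$ gives
\[
\dim PH^*(M)=\dim H^d(M)=\mathbb H(-1,0)=\mathbb H(0,1)=\dim H^*(M_0).
\]
Specialisation preserves tautological classes, and these span $H^*(M_0)$. So $\spe$ maps the tautological subring of $PH^*(M)$ onto $H^*(M_0)$. By the equality of dimensions, this subring is all of $PH^*(M)$ and $\spe$ is an isomorphism on it.
\end{proof}

\subsection{The Harder--Narasimhan stratification}

Choose rational numbers $\alpha_{j,m}$ which are strictly decreasing in $m$. A balanced set $D'$ with $n'>0$ labels over each marked point has \emph{rank} $n'$ and \emph{slope} $\frac1{n'}\sum_{D'}\alpha_{j,m}$. We choose $\alpha$ so that distinct balanced sets have distinct slopes.

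An invariant subspace of a flagged system is again a flagged system. Its labels are the positions at which the induced flags jump, and the quotient has the complementary labels. This defines stability and Harder--Narasimhan filtrations in the usual way. They agree with the corresponding notions for the star-shaped quiver with relations \cite[Sec.~4]{Yam08}, so that the strata are the Morse strata considered in \cite{Wil17}. By the choice of $\alpha$, semistability is equivalent to stability. A Harder--Narasimhan type is thus a partition of $D$ into balanced \emph{blocks} $D_1,\dots,D_r$, listed by decreasing slope.

Stable systems have only scalar endomorphisms. They have a moduli variety $\cM_\eps(D)$, and the eigenvalue map
\[
\pi:\cM_\eps(D)\to T_\eps(D)
\]
is smooth, also in the family over $\eps$. Its fibres are quiver varieties of the star-shaped quiver, with a generic stability parameter. Since there is a tautological line bundle of weight one, the moduli stack is $\cM_\eps(D)\times B\C^*$.

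\begin{lemma}\label{lem:HN}
Let $D_1,\dots,D_r$ be blocks of ranks $n_1,\dots,n_r$. The stack of flagged systems of this type is an iterated vector bundle stack over $\prod_c(\cM_\eps(D_c)\times B\C^*)$, of relative dimension $(k-2)\sum_{c<c'}n_cn_{c'}$. This holds in the family over $\eps$, and over any field.
\end{lemma}

\begin{proof}
By induction it suffices to describe the extensions with given labels of a system $V''$ by a stable system $V'$, where the slope of $V'$ exceeds all the Harder--Narasimhan slopes of $V''$. Split the underlying vector space and put $E=\Hom(V'',V')$. The labels determine a split flag at each marked point $j$. Let $E_j\subset E$ be the subspace of maps preserving it.

Every choice of $(y_j,F_j)$ is obtained by adding some $b\in E_j$ to the split endomorphism and then conjugating the endomorphism and the flag by $1+u$, with $u\in E$. The pair $(u,b)$ is unique modulo a linearly embedded copy of $E_j$. So the choices form a vector space of dimension $\dim E$. The off-diagonal block of $y_j$ is $b+uy_j''-y_j'u$, and the relation is a linear map from the sum of these $k$ spaces to $E$.

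Under the trace pairing, the dual of the cokernel consists of the maps $V'\to V''$ which intertwine the $y_j$ and annihilate every $E_j$. Since the labels of $V'$ and $V''$ are disjoint, the second condition says that the map preserves the flags. Such a morphism is zero by the assumption on slopes. Hence the solutions form a vector bundle of rank $(k-1)\dim E$. Changing the splitting divides this by the additive group $E$.
\end{proof}

\subsection{The pure cohomology of the stable locus}

To apply Theorem \ref{thm:MN} at non-generic eigenvalues, we need to know that the fibres of $\pi$ are connected. We prove this by a point count of the kind used in \cite{HLRV11}.

\begin{lemma}\label{lem:connected}
Every fibre of $\pi:\cM_1(D)\to T_1(D)$ is connected or empty.
\end{lemma}

\begin{proof}
In this proof $q$ is the order of a finite field, $G_n=\GL(n,\mathbb F_q)$, and the eigenvalues $e_{j,m}$ lie in $\mathbb F_q^*$. For a balanced set $D'$ of rank $n'$, write $e^{D'}$ for the product of its eigenvalues. Let $z(D')$ and $z^{st}(D')$ be the numbers of all systems and of stable systems with these labels and eigenvalues. In both cases we count points of the stack and multiply by $q^{-(k-2)\binom{n'}2}$.

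For an irreducible character $\chi$ of $G_n$, let $\chi^U$ be the character of the diagonal torus on the $U$-invariants. The sum of $\chi(g_j)$ over all pairs $(g_j,F_j)$ with eigenvalues $e_j$ is $|G_n|(q-1)^{-n}\chi^U(e_j)$. Frobenius' formula therefore gives
\[
q^{(k-2)\binom n2}z(D)=(q-1)^{-kn}\sum_\chi\Big(\frac{|G_n|}{\chi(1)}\Big)^{k-2}\prod_{j=1}^k\chi^U(e_j).
\]
Only principal series characters contribute. By \cite{Gre55}, these are indexed by families of partitions $\lambda_\psi$ of sizes $n_\psi$, one for each character $\psi$ of $\mathbb F_q^*$, with $\sum n_\psi=n$. The character $\chi$ is parabolically induced from the unipotent characters $\chi_{\lambda_\psi}$ twisted by $\psi\circ\det$. Hence
\[
\frac{|G_n|}{\chi(1)}=q^{\binom n2}\prod_\psi q^{-\binom{n_\psi}2}\frac{|G_{n_\psi}|}{\chi_{\lambda_\psi}(1)} .
\]
Also, $\chi^U$ is the sum of the characters of the torus in which each $\psi$ occurs $n_\psi$ times. Each has multiplicity $\prod_\psi f^{\lambda_\psi}$, where $f^\lambda$ is the degree of the irreducible representation $\lambda$ of the symmetric group. It follows that there are numbers $c(D')$, depending only on $q$, $k$ and the rank of $D'$, with $c(\emptyset)=1$ and
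\[
z(D)=\sum_{D=\sqcup_\psi D_\psi}\ \prod_\psi c(D_\psi)\,\psi(e^{D_\psi}).
\]
The sum is over decompositions into balanced sets, which may be empty. The same formula holds for every balanced subset of $D$.

Consider the commutative ring with basis $x^{D'}$ indexed by balanced subsets, where $x^{D'}x^{D''}$ is $x^{D'\sqcup D''}$ for disjoint sets and zero otherwise. Define $\ell$ by $\sum\ell(D')x^{D'}=\log\sum c(D')x^{D'}$. The map $x^{D'}\mapsto\psi(e^{D'})x^{D'}$ is a ring automorphism, so
\[
\log\sum z(D')x^{D'}=\sum_\psi\sum_{D'}\ell(D')\psi(e^{D'})x^{D'}=(q-1)\sum_{e^{D'}=1}\ell(D')x^{D'} .
\]
On the other hand, Lemma \ref{lem:HN} shows that the left side is $\sum_{D'\neq\emptyset}z^{st}(D')x^{D'}$. Thus $z^{st}(D)=(q-1)\ell(D)$ whenever $e^D=1$.

Now spread out any two complex fibres of $\pi$ over a finitely generated ring. Their reductions have the same number of points over every finite field, and they are smooth of the same pure dimension. By the Lang--Weil estimates they have the same number of connected components. The result follows from Proposition \ref{prop:generic}.
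\end{proof}

\begin{proposition}\label{prop:stable}
Let $D_1,\dots,D_r$ be label sets, possibly with different numbers of marked points. Let $Y\subset\prod_cT_\eps(D_c)$ be a subvariety isomorphic to $\G_\eps^b$, and let $\mathcal S$ be its preimage in $\prod_c(\cM_\eps(D_c)\times B\C^*)$. The tautological classes define a surjection
\[
\bigotimes_cS_{D_c}/K_{D_c}\to PH^*(\mathcal S).
\]
For $\eps=0$ this is an isomorphism onto $H^*(\mathcal S)$.
\end{proposition}

\begin{proof}
For $\eps=0$ the family is locally trivial over a contractible base, and the statement is Theorem \ref{thm:additive}. For $\eps\ne0$ we rescale to $\eps=1$. By Lemma \ref{lem:connected} and Theorem \ref{thm:MN}, tautological classes generate the pure cohomology of every fibre of each map $\pi$. Lemma \ref{lem:fibration}(2) and Proposition \ref{prop:generic} show that $K_{D_c}$ vanishes on the whole stack $\cM_1(D_c)\times B\C^*$. So the map is well defined. Since $Y$ is a torus, it is surjective by Lemma \ref{lem:fibration}(1) and the K\"unneth formula.
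\end{proof}

\section{Comparison of the additive and multiplicative relations}\label{sec:gluing}

We now return to an arbitrary quiver. Section \ref{subsec:edges} expresses the edges in terms of Springer sheaves. Sections \ref{subsec:constancy} and \ref{subsec:comparison} compute the pure cohomology in the presence of flags (Theorem \ref{thm:flags}). In Section \ref{subsec:remove} we remove the flags and deduce the theorems of the introduction.

\subsection{The complex associated to the edges}\label{subsec:edges}

Define
\[
\mathfrak a=\bigoplus_{a\in\bar{\mathcal E}}\End(V_{h(a)}),\qquad m:R\to\mathfrak a,\quad m(x)=(x_ax_{a^*})_a,\qquad\cK=m_*\omega_R .
\]
The complex $\cK$ has weights $\ge0$. It is equivariant for the group $\hat G=\prod_{a\in\bar{\mathcal E}}\GL(V_{h(a)})$, whose Lie algebra is $\mathfrak a$, since the two ends of an edge can be acted on separately. Let $\mathfrak t\subset\mathfrak b\subset\mathfrak a$ be the diagonal and upper triangular subalgebras.

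A \emph{matching} $w$ consists of a bijection, for each $a\in\mathcal E$, between a subset of $\{1,\dots,v_{h(a)}\}$ and a subset of $\{1,\dots,v_{t(a)}\}$. Let $\mathfrak t_w\subset\mathfrak t$ be the subspace on which matched entries of the $a$ and $a^*$ components are equal and all unmatched entries are zero. Consider the smooth variety of points $(y_a)\in\mathfrak a$ equipped with invariant complete flags, such that the ordered eigenvalues lie in $\mathfrak t_w$. Let $\mathcal J_w$ be the direct image of its dualising complex under the proper map to $\mathfrak a$. This complex is pure of weight $0$.

\begin{lemma}\label{lem:constituents}
Every simple constituent of a perverse cohomology sheaf of $\cK$ is, up to shift, a direct summand of some $\mathcal J_w$.
\end{lemma}

\begin{proof}
Let $\Res$ be parabolic restriction, given by $!$-restriction to $\mathfrak b$ followed by direct image to $\mathfrak t$. Let $\Ind$ be its left adjoint. With the standard shifts, both are exact for the perverse $t$-structures. For a product of general linear groups, $\Res$ kills no non-zero equivariant perverse sheaf, since the only cuspidal datum is the one on the torus. For these facts see \cite{Gun18}, and also \cite{BY21}.

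By base change, $\Res\cK$ is a shift of the direct image to $\mathfrak t$ of the dualising complex of $m^{-1}(\mathfrak b)$. Stratify this variety by the Borel orbit of $(x_a)_{a\in\mathcal E}$. Each orbit contains a unique tuple of partial permutation matrices, that is, a matching $w$. For this tuple, the conditions that $x_ax_{a^*}$ and $x_{a^*}x_a$ be upper triangular say that certain entries of $x_{a^*}$ vanish. If $x_a$ has a $1$ in position $(r,c)$, then the entry $(c,r)$ of $x_{a^*}$ is unconstrained. It equals both $(x_ax_{a^*})_{rr}$ and $(x_{a^*}x_a)_{cc}$. All other diagonal entries of the two products vanish. So the stratum is a vector bundle over the product of the orbit with $\mathfrak t_w$. Therefore every constituent of $\Res\cK$ is the constant perverse sheaf on some $\mathfrak t_w$.

Let $\mathcal F$ be a simple constituent of $\cK$. By exactness, the non-zero perverse sheaf $\Res\mathcal F$ has a subobject $\Q_{\mathfrak t_w}[\dim\mathfrak t_w]$. Adjunction gives a non-zero map $\Ind\Q_{\mathfrak t_w}[\dim\mathfrak t_w]\to\mathcal F$. Its source is a shift of $\mathcal J_w$, and it is semisimple by the decomposition theorem.
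\end{proof}

Define $Z(\eps,\xi)$ in the same way as $X(\eps,\xi)$, but with each product $x_ax_{a^*}$ replaced by an independent matrix $y_a$. It has a map $\rho$ to $\mathfrak a$. For an equivariant complex $\mathcal G$ on $\mathfrak a$, put
\[
\cH_{\eps,\xi}(\mathcal G)=H^*_G(Z(\eps,\xi),\rho^!\mathcal G).
\]
By base change,
\begin{equation}\label{eqn:base-change}
\cH_{\eps,\xi}(\cK)=H^{\BM}_G(X(\eps,\xi)),\qquad\cH_{\eps,\xi}(\mathcal J_w)=H^{\BM}_G(Z_w(\eps,\xi)),
\end{equation}
where $Z_w(\eps,\xi)$ is described as follows. At the vertex $i$, the matrices $y_a^{[\sigma(a)]}$ and $y_p$ with their flags form a flagged system. Call its label set $D^i$. Then $Z_w(\eps,\xi)\subset\prod_i\cY_\eps(D^i)$ is cut out by the conditions
\begin{equation}\label{eqn:matching}
\begin{cases}
s=\xi_{p,m}&\text{at the label $(p,m)$ of a marked point,}\\
s=0&\text{at an unmatched label of an edge,}\\
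s*s'=0&\text{at a matched pair of labels.}
\end{cases}
\end{equation}

\subsection{Independence of the eigenvalues}\label{subsec:constancy}

\begin{proposition}\label{prop:constancy}
The groups $H^{\BM}_G(X(1,\xi))$ form a local system on the space of generic $\xi$.
\end{proposition}

\begin{proof}
Consider the complexes $\mathcal G$ for which the direct image of $\rho^!\mathcal G$ to the space of generic $\xi$ is locally constant. This class is closed under shifts, summands and extensions. By Lemma \ref{lem:constituents} it suffices to show that it contains $\mathcal J_w$. We may check this before dividing by the group, and with one flag at each vertex fixed.

Apply Lemma \ref{lem:cells} at every vertex and impose \eqref{eqn:matching}. Each stratum becomes the product of an affine space with the solutions of a system of flow equations. The graph $\Gamma$ is the union of the graphs at the vertices, with one further edge for each matched pair. The element $b_r$ is $\eta_r$ times the product of the numbers $1+\xi_{p,m}$ over the marked labels in the row $r$.

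A component of $\Gamma$ determines a non-empty balanced set of marked labels, and the product of its signs is $1$. So for generic $\xi$ the stratum is empty unless $\Gamma$ is connected. If $\Gamma$ is connected, a spanning tree identifies the stratum with a trivial family. The proposition follows from the localisation triangles.
\end{proof}

\subsection{Specialisation of the pure cohomology}\label{subsec:comparison}

From now on $\xi=\xi(\eps)$ is the curve \eqref{eqn:curve}. We write $\cH_\eps(\mathcal G)$ for $\cH_{\eps,\xi(\eps)}(\mathcal G)$, and $P\cH_\eps(\mathcal G)$ for its pure part.

\begin{proposition}\label{prop:springer}
The space $\cH_0(\mathcal J_w)$ is pure, and for small $\eps>0$ the map $\spe:P\cH_\eps(\mathcal J_w)\to\cH_0(\mathcal J_w)$ is an isomorphism.
\end{proposition}

\begin{proof}
Stratify the family $Z_w$ by the Harder--Narasimhan types at the vertices. A stratum is given by a collection of blocks $D_c$. By Lemma \ref{lem:HN}, its quotient stack is an iterated vector bundle stack over the preimage of a subvariety $Y_\eps\subset\prod_cT_\eps(D_c)$, namely the one defined by \eqref{eqn:matching}.

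The equations $s(D_c)=0$ are then flow equations in $\G_\eps$. The nodes of the graph are the blocks, and its edges are the matched pairs. Every block contains marked labels, and the marked labels in a component form a balanced set. Since $\xi(\eps)$ is generic, including at $\eps=0$, there are two possibilities. If the graph is disconnected, the stratum is empty for all $\eps\in C$. If it is connected, then $Y_\eps\cong\G_\eps^b$, where $b$ is its first Betti number, and the stratum is smooth over $C$.

In the second case we apply Proposition \ref{prop:stable}. The pure cohomology of the stratum at $\eps$ is a quotient of $\bigotimes_cS_{D_c}/K_{D_c}$. The cohomology of the stratum at $0$ equals this ring. Since $\spe$ preserves the fundamental class and the tautological classes, it is an isomorphism from the first space to the second.

Now add the strata one at a time. Let $Z'\subset Z$ be closed unions of strata such that $Z''=Z\setminus Z'$ is a single stratum. At $\eps=0$ all the equivariant homology is pure and even, so the long exact sequence splits. With \eqref{eqn:right-exact} we obtain a commutative diagram with exact rows
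\[
\begin{array}{ccccccc}
&PH^{\BM}_G(Z'_\eps)&\to&PH^{\BM}_G(Z_\eps)&\to&PH^{\BM}_G(Z''_\eps)&\to0\\
&\downarrow&&\downarrow&&\downarrow&\\
0\to&H^{\BM}_G(Z'_0)&\to&H^{\BM}_G(Z_0)&\to&H^{\BM}_G(Z''_0)&\to0 .
\end{array}
\]
The outer vertical maps are isomorphisms by induction, and hence so is the middle one.
\end{proof}

To pass from $\mathcal J_w$ to $\cK$ we use a weight decomposition in the sense of Bondarko \cite{Bon10}. Call a bounded complex of equivariant mixed Hodge modules on $\mathfrak a$ \emph{admissible} if the constituents of its underlying complex satisfy the conclusion of Lemma \ref{lem:constituents}.

\begin{lemma}\label{lem:weight-decomposition}
Let $\mathcal G$ be admissible of weights $\ge0$. There is a triangle $P\to\mathcal G\to\mathcal G'$ such that $\mathcal G'$ is admissible of weights $\ge1$, and $P$ is a direct summand of a finite sum of complexes $H\otimes\mathcal J_w[j]$, where $H$ is a pure Hodge structure of weight $-j$.
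\end{lemma}

\begin{proof}
The perverse and weight filtrations express $\mathcal G$ as an iterated extension of shifts of pure Hodge modules, each of weight $\geq0$ as a complex. Suppose first that $\mathcal G$ is a single such shift. If its weight is positive, take $P=0$. If its weight is zero, take $P=\mathcal G$. This has the required form: the evaluation map from the sum of the $\Hom(\mathcal J_w[j],\mathcal G)\otimes\mathcal J_w[j]$, with $\mathcal J_w[j]$ in the same perverse degree as $\mathcal G$, is a surjection of pure Hodge modules, so it splits.

Now let $\mathcal G_1\to\mathcal G\to\mathcal G_2$ be a triangle, with decompositions $P_l\to\mathcal G_l\to\mathcal G_l'$ already constructed. The composite $P_2\to\mathcal G_1[1]$ vanishes by weights, so $P_2$ lifts to $\mathcal G$. The cone of $P_1\oplus P_2\to\mathcal G$ is an extension of $\mathcal G_2'$ by $\mathcal G_1'$.
\end{proof}

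\begin{theorem}\label{thm:flags}
For every generic $\xi$, the Kirwan map induces an isomorphism
\[
S/K\cong PH^*_G(X(1,\xi)).
\]
\end{theorem}

\begin{proof}
Apply Lemma \ref{lem:weight-decomposition} to $\cK$ to obtain a triangle $P_0\to\cK\to\cK'$. Apply it again to $\cK'[-1]$, which has weights $\geq0$, to obtain $P_1\to\cK'[-1]$ with cone of weights $\ge1$. By \eqref{eqn:right-exact}, the sequence
\[
P\cH_\eps(P_1)\to P\cH_\eps(P_0)\to P\cH_\eps(\cK)\to0
\]
is exact for every $\eps\in C$, including $\eps=0$.

Proposition \ref{prop:springer} passes to shifts, to tensor products with pure Hodge structures, and to summands. So for small $\eps>0$, specialisation is an isomorphism $P\cH_\eps(P_l)\to P\cH_0(P_l)$ for $l=0,1$. By naturality it is an isomorphism on the cokernels. Using \eqref{eqn:base-change} and Poincar\'e duality, this gives
\[
\spe:PH^*_G(X(\eps,\xi(\eps)))\xrightarrow{\ \cong\ }PH^*_G(X(0,\zeta)).
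\]
This map commutes with $\kappa$, and its target is $S/K$ by Lemma \ref{lem:loops}. The theorem therefore holds for the generic parameter $\eps\,\xi(\eps)$. By Proposition \ref{prop:constancy} it holds for all generic parameters.
\end{proof}

\subsection{Removing the flags}\label{subsec:remove}

Let $\xi$ be generic, ordered so that equal eigenvalues at each marked point are consecutive. Let $W$ be the product of symmetric groups permuting equal eigenvalues at each marked point. Let $\Delta\in S$ be the product of its $N$ positive roots. Define $X^\circ(\eps,\xi)$ to be the variety of solutions of \eqref{eqn:relation}, without flags, in which each $y_p$ is diagonalisable with the prescribed eigenvalues. The Chern classes of the eigenbundles give a map $S^W\to H^*_G(X^\circ(\eps,\xi))$.

\begin{proposition}\label{prop:remove}
For $\eps\in\{0,1\}$, this map induces an isomorphism
\[
S^W/\{f\in S^W:\Delta f\in K\}\cong PH^*_G(X^\circ(\eps,\xi)).
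\]
Multiplication by $\Delta$ identifies the left side with the sign-isotypic part $(S/K)^{\sgn}$, raising degrees by $2N$.
\end{proposition}

\begin{proof}
Consider the direct image of the dualising complex under the map which forgets the flags from the pairs $(y_p,F_p)$. This is induced from the Springer sheaf of the centraliser of $\xi$. By Springer theory \cite{BM83} it carries an action of $W$. The action fixes the fundamental class and is compatible with the permutation action on $S$. The sign-isotypic summand is the dualising complex of the product of the semisimple conjugacy classes, up to a shift and a Tate twist. Base change therefore gives a $W$-action on $H^*_G(X(\eps,\xi))$ for which $\kappa$ is equivariant, and an $S^W$-linear isomorphism of mixed Hodge structures
\[
H^{*+2N}_G(X(\eps,\xi))^{\sgn}\cong H^*_G(X^\circ(\eps,\xi))(-N).
\]
By Theorem \ref{thm:flags} or Lemma \ref{lem:loops}, the pure part of the left side is $(S/K)^{\sgn}$. Since $S^{\sgn}=\Delta S^W$, this is a cyclic $S^W$-module generated by $\Delta$. Hence $PH^*_G(X^\circ(\eps,\xi))$ is cyclic with a generator in degree zero, which we may take to be $1$. Its annihilator is that of $\Delta$.
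\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\mathcal L=\emptyset$ and one marked point $p$ at each vertex, and put $1+\xi_{p,m}=q_{i(p)}^{-1}$. Then $\xi$ is generic, $X^\circ(1,\xi)$ is the space of solutions of \eqref{eqn:mult}, and $S^W=H^*(BG)$. Proposition \ref{prop:remove} gives (1), after removing the factor $H^*(B\C^*)$ from both sides. If ${\bf v}$ is indivisible, then $X^\circ(0,\xi)/G=\mathfrak M_\zeta(Q,{\bf v})$ for $\xi_{p,m}=-\zeta_{i(p)}$. The same proposition gives the same kernel, which proves (3).

For (2), let $\tilde{\mathfrak M}=X(0,\xi')/G$, where $\xi'$ is generic with distinct entries. This variety has dimension $2p({\bf v})+2N$. The group $W$ acts on its cohomology by reordering the eigenlines and applying parallel transport, so $\kappa$ is equivariant. The main theorem of \cite{HLRV13b} states that
\[
A_{\bf v}(x)=\sum_j\dim H^{2j}_c(\tilde{\mathfrak M})^{\sgn}\,x^{j-p({\bf v})-N}.
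\]
By Proposition \ref{prop:remove}, we have $PH^{2l}(\cM_q(Q,{\bf v}))\cong H^{2l+2N}(\tilde{\mathfrak M})^{\sgn}$. Poincar\'e duality pairs this space with the term $j=2p({\bf v})+N-l$. Its dimension is therefore the coefficient of $x^{p({\bf v})-l}$ in $A_{\bf v}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:character}]
Let $Q$ have one vertex of dimension $n$, with $g$ loops and $k$ marked points. Order the edges so that $a^*$ follows $a$, and take $\mathcal L=\mathcal E$. With $A=x_a$ and $B=1+x_{a^*}x_a$ we have
\[
(1+x_ax_{a^*})(1+x_{a^*}x_a)^{-1}=ABA^{-1}B^{-1}.
\]
So $X^\circ(1,\xi)/G=\cM_B$ when $1+\xi_p$ lists the eigenvalues of $C_p$. Our notion of genericity agrees with that of \cite{HLRV11}. Proposition \ref{prop:remove} shows that $PH^*(\cM_B)$ is generated by the stated classes. It also shows that this ring depends only on $g$ and $\boldsymbol\mu$, and is unchanged if we take $\mathcal L=\emptyset$.

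Choose a generic $q$ for the comet-shaped quiver and the dimension vector ${\bf v}_{\boldsymbol\mu}$. By \cite[Sec.~8]{CBS06}, its multiplicative quiver variety is $X^\circ(1,\xi)/G$ with $\mathcal L=\emptyset$, for some generic $\xi$ with multiplicities $\boldsymbol\mu$. The remaining statements now follow from Theorem \ref{thm:main}.
\end{proof}

\end{document}
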